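\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\def \le {\leqslant}
\def \ge {\geqslant}

\begin{document}

\begin{Large}
\centerline{\bf On square root cancellation in Weyl sums}
\end{Large}
\vskip+1.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}\,\, For every $d\ge 2$ the set
$$
\Big\{ (\alpha_1,\dots,\alpha_d)\in\mathbb{R}^d:\,\, \sup_{N\ge 1}\, \frac{1}{\sqrt N}\,
\Big|\sum_{n=1}^N e(\alpha_1n+\dots+\alpha_dn^d)\Big|<\infty\Big\}
$$
is shown to have Hausdorff dimension $d$, where $e(t)=e^{2\pi i t}$. The case $d=2$ is classical. Only two coefficients have to be chosen, and
arbitrary bounded weights are allowed. The proof combines a local fourth moment estimate with the method of Peres and Schlag.
\vskip+1.5cm

{\bf 1.\,\, Introduction.} Our main result concerns the weighted sums
$$
S(N;x,y)=\sum_{n=1}^N a_n\, e(xn+yn^d).
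$$

{\bf Theorem 1.}\,\,{\it For each integer $d\ge 2$ there is a constant $C_0(d)$ with the following property. Let $C\ge C_0(d)$ and let $a_n$ be
complex numbers with $|a_n|\le 1$. Then the set
$$
\{ (x,y)\in[0,1]^2:\,\, |S(N;x,y)|\le C\sqrt N\,\,\text{ for all }\, N\ge 1\}
$$
has Hausdorff dimension at least $2-C^{-1/3}$. If $|a_n|=1$ for all $n$, the same holds for the subset on which, in addition,
$$
\max_{M\le N}|S(M;x,y)|\ge C^{-1}\sqrt N\quad\text{for all }\, N\ge 1 .
$$}

Any further terms of a polynomial phase can be absorbed into the weights. Together with a slicing theorem (see Section 5) this gives a statement
about ordinary Weyl sums.

{\bf Corollary.}\,\,{\it Let $d\ge 2$. The set of $(\alpha_1,\dots,\alpha_d)\in\mathbb{R}^d$ such that
\begin{equation}
\sum_{n=1}^N e(\alpha_1n+\dots+\alpha_dn^d)=O(\sqrt N),\qquad N\to\infty, \label{W}
\end{equation}
has Hausdorff dimension $d$. Moreover, let $2\le j\le d$ and let all coefficients except $\alpha_1$ and $\alpha_j$ be fixed arbitrarily. Then the
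pairs $(\alpha_1,\alpha_j)$ satisfying (\ref{W}) form a set of Hausdorff dimension $2$.}

For example, every real number is the coefficient $\alpha_3$ in some solution of (\ref{W}) with $d=3$. Also, for each $d$ the bound (\ref{W}) holds
for some binomial $xn+yn^d$ with irrational $y$.

For $d=2$ the Corollary is known. Hardy and Littlewood \cite{HL} proved (\ref{W}) whenever $\alpha_2$ has bounded partial quotients, and by
Jarn\'{\i}k's theorem \cite{J} such numbers form a set of dimension one. Their proof rests on the approximate functional equation for theta sums,
which is not available in higher degree or in the presence of weights. For $d\ge 3$ it was, as far as we know, an open question whether (\ref{W})
holds for even one polynomial with irrational leading coefficient.

The closest earlier results in higher degree are metric. For almost all coefficients the sum in (\ref{W}) is at most $N^{1/2+o(1)}$ (see Chen and
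Shparlinski \cite{CS1,CS2}), and Carleson's theorem \cite{Ca} with partial summation gives $O(\sqrt N(\log N)^{1/2+\delta})$ for any $\delta>0$.
Chen, Kerr, Maynard and Shparlinski \cite{CKMS} showed that for almost all coefficients the modulus of the sum lies between two positive multiples
of $\sqrt N$ for infinitely many $N$, and they allow weights of modulus one. Theorem 1 controls all $N$ at once, and it cannot hold almost
everywhere. Indeed, by a theorem of Fedotov and Klopp \cite{FK}, for $d=2$ the set in the Corollary has Lebesgue measure zero.

Our argument needs two free coefficients. It does not decide whether (\ref{W}) can hold for a monomial $\alpha n^d$ with irrational $\alpha$ and
$d\ge 3$. An example at the end of the paper shows that for general weights the linear coefficient alone is not enough.

Theorem 1 is proved in Sections 2--5. We build nested unions of rectangles and estimate their measures by the inductive method of Peres and Schlag
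\cite{PS}. At each step we discard the rectangles on which certain auxiliary sums $G_{k,r}$ are large. These sums measure the correlation between
terms with $n\asymp 2^k$ at distance about $2^{k-r}$ from each other. The main point (Lemma 3) is that weak local bounds for $G_{k,r'}$, $r'>2r$,
imply a strong local bound for $G_{k,r}$. As a result, the condition on $G_{k,r}$ involves only $O(r)$ steps of the construction and fails with
probability exponentially small in $r$. Lemma 3 uses the $L^4$ orthogonality argument of Fefferman \cite{Fe} and C\'ordoba \cite{Co} and a Whitney
decomposition as in \cite{TVV}. The comparison of square functions at different scales is in the spirit of the high--low method of Guth, Maldague
and Wang \cite{GMW}.

\bigskip
{\bf 2.\,\, Parameters.}

Fix $d$ and the weights $a_n$. The constants $c_1,c_2$ and those implied by $\ll$, $\asymp$ and $O$ depend only on $d$. Let $R$ be an integer which
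is large in terms of $d$, and put
\begin{equation}
\varepsilon=2^{-R/5}\le\frac1{40},\qquad \eta=-\log_2(1-2\varepsilon)\le 3\varepsilon . \label{eps}
\end{equation}
For integers $1\le r\le k$ put
$$
s(k,r)=\max(0,\,k-3r).
$$
A triple of integers $(k,r,t)$ is called {\it admissible} if
\begin{equation}
R\le r\le k,\qquad s(k,r)<t\le k+1 . \label{adm}
\end{equation}

An {\it interval of rank} $i\ge 0$ is a set $[b2^i,(b+1)2^i)\cap\mathbb{Z}$, and the integer $b$ is its {\it index}. Let
$T_k=[2^k,2^{k+1})\cap\mathbb{Z}$. For $0\le i\le k$ let ${\cal I}_{k,i}$ be the family of the $2^{k-i}$ intervals of rank $i$ contained in $T_k$.

The {\it level} of a pair of distinct integers $n,m$ is the largest integer $l\ge 0$ such that
$$
\big|\lfloor n/2^l\rfloor-\lfloor m/2^l\rfloor\big|\ge 2 .
$$
If $|n-m|=1$ there is no such $l$, and we define the level to be $0$. Three facts follow directly from this definition.

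(L1) A pair of level $l$ satisfies $|n-m|<4\cdot 2^l$.

(L2) For $l\ge 1$, whether a pair has level $l$ depends only on the two intervals of rank $l$ containing $n$ and $m$. If it has level $l$, then the
indices of these intervals differ by $2$ or $3$, and so $|n-m|>2^l$.

(L3) Two distinct elements of one interval of rank $i$ have level less than $i$.

Write $z=(x,y)$ and consider the following functions of $z$:
$$
f_n=a_n\,e(xn+yn^d),\qquad S_I=\sum_{n\in I}f_n .
$$
For $0\le i\le j\le k$ and $J\in{\cal I}_{k,j}$ put
$$
M_i(J)=\sum_{\substack{I\in{\cal I}_{k,i}\\ I\subseteq J}}|S_I|^2,\qquad
D_{l,i}(J)=\sum_{\substack{I\in{\cal I}_{k,i}\\ I\subseteq J}}\;\,
\sum_{\substack{n,m\in I,\,\, n\ne m\\ (n,m)\text{ has level }l}} f_n\overline{f_m}.
$$
Expanding the squares and using (L3) we get
\begin{equation}
M_i(J)=\sum_{n\in J}|a_n|^2+\sum_{0\le l<i}D_{l,i}(J). \label{id}
\end{equation}
Finally, for $1\le r\le k$ define
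\begin{equation}
G_{k,r}=4^{-k}\sum_{k-r<i\le j\le k}\;\,\sum_{J\in{\cal I}_{k,j}}|D_{k-r,i}(J)|^2 . \label{G}
\end{equation}

\bigskip
{\bf 3.\,\, Sets.}

A {\it cell of order} $s\ge 0$ is a closed rectangle
$$
\left[\frac{b}{2^s},\frac{b+1}{2^s}\right]\times\left[\frac{b'}{2^{ds}},\frac{b'+1}{2^{ds}}\right]\subseteq[0,1]^2,\qquad b,b'\in\mathbb{Z}.
$$
The corresponding box of frequencies is
$$
\Pi_s=[-2^s,2^s]\times[-2^{ds},2^{ds}].
$$
We denote Lebesgue measure by $\mu$. For a bounded continuous function $F$ on $\mathbb{R}^2$ we use the local averages
$$
\langle F\rangle_s(z)=\iint_{\mathbb{R}^2}F(x+2^{-s}u,\,y+2^{-ds}v)\,\omega(u)\,\omega(v)\,du\,dv,\qquad \omega(u)=\frac{1}{\pi(1+u^2)} .
$$

For an admissible triple $(k,r,t)$ let ${\cal A}(k,r,t)$ be the family of cells of order $t$ which contain a point $z$ with
\begin{equation}
\langle G_{k,r}\rangle_t(z)>2^{-r/2}, \label{bad}
\end{equation}
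and let $A(k,r,t)$ be the union of these cells.

In order to estimate the dimension we allow some extra cells to be discarded. For each $t\ge 1$ let ${\cal U}_t$ be an arbitrary family of cells of
order $t$ whose union $U_t$ satisfies
\begin{equation}
\mu(U_t)\le\varepsilon(1-2\varepsilon)^t . \label{U}
\end{equation}
Put $B_0=[0,1]^2$. For $t\ge 1$ let $B_t$ be the union of those cells of order $t$ which are contained in $B_{t-1}$, do not belong to ${\cal U}_t$,
and do not belong to ${\cal A}(k,r,t)$ for any admissible triple $(k,r,t)$. The sets $B_t$ are compact and decreasing.

Define also
$$
E=\{z\in[0,1]^2:\,\, \langle G_{k,r}\rangle_{k+1}(z)\le 2^{-r/2}\,\text{ whenever }\, R\le r\le k\}.
$$
This set does not depend on the families ${\cal U}_t$. Since $(k,r,k+1)$ is admissible for $R\le r\le k$, we have
\begin{equation}
\bigcap_{t\ge 0}B_t\subseteq E . \label{BE}
\end{equation}
We shall show that $E$ has dimension at least $2-\eta$ and that the required bounds for $S(N;x,y)$ hold on $E$.

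\bigskip
{\bf 4.\,\, Lemmata.}

{\bf Lemma 1.}\,\,{\it Let $F\ge 0$ be bounded and continuous, let $Q$ be a cell of order $s$, and let $z,z'\in Q$. Then

{\rm (a)} $\langle F\rangle_s(z')\le 9\,\langle F\rangle_s(z)$;

{\rm (b)} $\int_Q\langle F\rangle_t\,d\mu\ll\mu(Q)\,\langle F\rangle_s(z)$ for every $t\ge s$.

\noindent Further, let $F_\nu$ be finitely many trigonometric polynomials.

{\rm (c)} Suppose that for each $\nu$ there are at most $K$ indices $\nu'$ such that some frequency of $F_\nu$ differs from some frequency of
$F_{\nu'}$ by a vector in $\Pi_s$. Then
$$
\Big\langle\Big|\sum_\nu F_\nu\Big|^2\Big\rangle_s\ll K\sum_\nu\langle|F_\nu|^2\rangle_s .
$$

{\rm (d)} If all frequencies of $F_\nu$ lie in $\Pi_s$, then $|F_\nu|^2\ll\langle|F_\nu|^2\rangle_s$ at every point.}

Proof.\,\, Part (a) holds because $\omega(u+h)\le 3\omega(u)$ for $|h|\le 1$.

Since $\omega\ge 1/(2\pi)$ on $[-1,1]$, the integral in (b) is at most $4\pi^2\mu(Q)\,\langle\langle F\rangle_t\rangle_s(z)$. The convolution of the
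Cauchy densities with scale parameters $\lambda\ge\lambda'$ is the Cauchy density with parameter $\lambda+\lambda'$, and this is at most twice the
density with parameter $\lambda$. Hence $\langle\langle F\rangle_t\rangle_s\le 4\langle F\rangle_s$, which gives (b).

For (c) consider
$$
w(u)=\left(\frac{\sin\pi u}{u}\right)^2+\left(\frac{\cos\pi u}{u-1/2}\right)^2 .
$$
We have $w\asymp\omega$, and the Fourier transform of $w$ vanishes outside $[-1,1]$. Replace $\omega$ by $w$ on the left side and expand the square.
The term $F_\nu\overline{F_{\nu'}}$ integrates to zero unless it has a frequency in $\Pi_s$. To the remaining terms apply
$2|F_\nu F_{\nu'}|\le|F_\nu|^2+|F_{\nu'}|^2$, and then return from $w$ to $\omega$.

For (d) take a Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]$. Then
$$
F_\nu(z)=\iint_{\mathbb{R}^2}F_\nu(x+2^{-s}u,\,y+2^{-ds}v)\,\varphi(u)\,\varphi(v)\,du\,dv .
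$$
As $|\varphi|\ll\omega$, the Cauchy--Schwarz inequality completes the proof.

\medskip
{\bf Lemma 2.}\,\,{\it Let $n,m,n',m'\in T_k$ and $0\le l,s\le k$. Suppose that $|n-m|\ge 2^l$ and
$$
(n-m,\,n^d-m^d)-(n'-m',\,{n'}^d-{m'}^d)\in\Pi_s .
$$
Then $|n-n'|+|m-m'|\ll 2^{s+k-l}$. If the two vectors are equal, then $n=n'$ and $m=m'$.}

Proof.\,\, By symmetry we may assume that $h=n-m\ge 2^l$. Put $g(u)=(u+h)^d-u^d$. For $u\ge 2^k$ we have
\begin{equation}
g'(u)=d\big((u+h)^{d-1}-u^{d-1}\big)\ge hu^{d-2}\ge 2^{l+(d-2)k}. \label{der}
\end{equation}
This proves the last assertion. In general $|m'+h-n'|\le 2^s$, and so
$$
|g(m')-({n'}^d-{m'}^d)|=|(m'+h)^d-{n'}^d|\ll 2^{s+(d-1)k}.
$$
Since $g(m)=n^d-m^d$ and $2^{ds}\le 2^{s+(d-1)k}$, it follows that
$$
|g(m)-g(m')|\ll 2^{s+(d-1)k}.
$$
By (\ref{der}) we obtain $|m-m'|\ll 2^{s+k-l}$. It remains to use $|n-n'|\le|m-m'|+2^s$.

\medskip
{\bf Lemma 3.}\,\,{\it Let $1\le r\le k$, $s=s(k,r)$ and $z\in\mathbb{R}^2$. If $s\ge 1$, assume that
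\begin{equation}
\langle G_{k,r'}\rangle_s(z)\le 2^{-r'/2}\qquad\text{for }\, 2r<r'\le k . \label{hyp}
\end{equation}
Then
$$
\langle G_{k,r}\rangle_s(z)\ll r^2\,2^{-r}.
$$}

Proof.\,\, Put $l=k-r$. All averages below are taken at $z$. There are at most $r^2$ pairs $(i,j)$ in (\ref{G}), so it suffices to show for each of
them that
\begin{equation}
\sum_{J\in{\cal I}_{k,j}}\langle|D_{l,i}(J)|^2\rangle_s\ll 4^k\,2^{-r}. \label{goal}
\end{equation}

First let $s=0$. The function $\sum_{b\in\mathbb{Z}}\omega(u+b)$ is bounded, so $\langle F\rangle_0\ll\int_{[0,1]^2}F\,d\mu$ for any
$\mathbb{Z}^2$-periodic $F\ge 0$. By the last assertion of Lemma 2, the products $f_n\overline{f_m}$ with distinct $n,m\in T_k$ have pairwise
different frequencies. By Parseval's identity, the left side of (\ref{goal}) is therefore at most a constant times the number of pairs of level $l$
in $T_k$. By (L1) this number is at most $8\cdot 2^{k+l}=8\cdot 4^k\,2^{-r}$.

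Now let $s=k-3r\ge 1$. Put $p=k-2r$, so that $1\le p<l$. By (L2), and because $j\ge i>l$, we can write
$$
D_{l,i}(J)=\sum_{(P,P')\in{\cal P}(J)}S_P\,\overline{S_{P'}},
$$
where ${\cal P}(J)$ is a set of pairs of intervals of rank $p$ contained in $J$. For $(P,P')\in{\cal P}(J)$, all pairs $(n,m)\in P\times P'$ have
level $l$, and so $|n-m|>2^l$.

Suppose that two of the products $S_P\overline{S_{P'}}$ and $S_{P_1}\overline{S_{P_1'}}$ have frequencies which differ by a vector in $\Pi_s$. Since
$s+k-l=p$, Lemma 2 shows that $P_1$ is within distance $O(2^p)$ of $P$, and $P_1'$ is within distance $O(2^p)$ of $P'$. Thus Lemma 1(c) applies with
$K\ll 1$ and gives
$$
\langle|D_{l,i}(J)|^2\rangle_s\ll\sum_{(P,P')\in{\cal P}(J)}\langle|S_P|^2|S_{P'}|^2\rangle_s .
$$
The sets ${\cal P}(J)$, $J\in{\cal I}_{k,j}$, are disjoint. By (L2), for each of their elements the intervals $L\supseteq P$ and $L'\supseteq P'$ of
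rank $l$ have indices differing by $2$ or $3$. We write $L\sim L'$ for this relation on ${\cal I}_{k,l}$. Summation over $J$ yields
\begin{equation}
\sum_{J\in{\cal I}_{k,j}}\langle|D_{l,i}(J)|^2\rangle_s\ll\sum_{L\sim L'}\langle M_p(L)M_p(L')\rangle_s
\le 4\sum_{L\in{\cal I}_{k,l}}\langle M_p(L)^2\rangle_s . \label{sq}
\end{equation}

We expand $M_p(L)$ by (\ref{id}). For $0\le l'<p$ the definition (\ref{G}) gives
$$
\sum_{L\in{\cal I}_{k,l}}|D_{l',p}(L)|^2\le 4^k\,G_{k,k-l'},
$$
and here $2r<k-l'\le k$. So Minkowski's inequality and (\ref{hyp}) imply
\begin{align*}
\Big(\sum_{L\in{\cal I}_{k,l}}\langle M_p(L)^2\rangle_s\Big)^{1/2}
&\le\big(2^{k-l}\,4^l\big)^{1/2}+2^k\sum_{2r<r'\le k}\langle G_{k,r'}\rangle_s^{1/2}\\
&\le 2^k\Big(2^{-r/2}+\sum_{r'>2r}2^{-r'/4}\Big)\ll 2^k\,2^{-r/2}.
\end{align*}
Together with (\ref{sq}) this proves (\ref{goal}) and the lemma.

\medskip
{\bf Lemma 4.}\,\,{\it Let $(k,r,t)$ be admissible and $s=s(k,r)$. Then
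$$
\mu\big(B_s\cap A(k,r,t)\big)\le c_1\,r^2\,2^{-r/2}\,\mu(B_s).
$$}

Proof.\,\, Let $Q$ be one of the cells of order $s$ which form $B_s$, and let $z\in Q$. If $s\ge 1$ and $2r<r'\le k$, then $s(k,r')<s$, so the triple
$(k,r',s)$ is admissible. By the construction of $B_s$ we have $Q\notin{\cal A}(k,r',s)$. Hence (\ref{hyp}) holds. In both cases $s=0$ and $s\ge 1$,
Lemma 3 and Lemma 1(b) now give
$$
\int_Q\langle G_{k,r}\rangle_t\,d\mu\ll r^2\,2^{-r}\mu(Q).
$$
By (\ref{bad}) and Lemma 1(a), the integrand exceeds $2^{-r/2}/9$ everywhere on $A(k,r,t)$. Therefore
$\mu(Q\cap A(k,r,t))\ll r^2\,2^{-r/2}\mu(Q)$, and we sum over $Q$.

\medskip
{\bf Lemma 5.}\,\,{\it For every $t\ge 1$ we have
$$
\mu(B_t)\ge(1-2\varepsilon)\,\mu(B_{t-1}).
$$
In particular, $\bigcap_{t\ge 0}B_t$ is not empty.}

Proof.\,\, We argue by induction, assuming the inequality for all smaller positive values of $t$. Then $\mu(B_{t-1})\ge(1-2\varepsilon)^{t-1}$, and
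(\ref{U}) gives
\begin{equation}
\mu(U_t)\le\varepsilon\,\mu(B_{t-1}). \label{one}
\end{equation}

Let $(k,r,t)$ be admissible and $s=s(k,r)$. By (\ref{adm}) we have $0\le t-1-s\le k-s\le 3r$. The inductive assumption and the inequality
$(20/19)^{12}<2$ show that
$$
\mu(B_s)\le(1-2\varepsilon)^{-3r}\mu(B_{t-1})\le 2^{r/4}\mu(B_{t-1}).
$$
Since $B_{t-1}\subseteq B_s$, Lemma 4 implies
$$
\mu\big(B_{t-1}\cap A(k,r,t)\big)\le c_1\,r^2\,2^{-r/4}\mu(B_{t-1}).
$$
For given $r$ and $t$, admissibility forces $t-1\le k<t+3r$, which leaves at most $4r$ values of $k$. Hence
\begin{equation}
\sum_{k,r}\mu\big(B_{t-1}\cap A(k,r,t)\big)\le 4c_1\sum_{r\ge R}r^3\,2^{-r/4}\,\mu(B_{t-1})\le\varepsilon\,\mu(B_{t-1}), \label{two}
\end{equation}
because $\varepsilon=2^{-R/5}$ and $R$ is large. The set $B_{t-1}\setminus B_t$ is covered by $U_t$ and the sets $A(k,r,t)$. So (\ref{one}) and
(\ref{two}) complete the induction. The last assertion follows by compactness.

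\medskip
{\bf Lemma 6.}\,\,{\it Let $(x,y)\in E$. Then for all $N\ge 1$
$$
|S(N;x,y)|\le c_2\,2^{R/2}\sqrt N .
$$
If $|a_n|=1$ for all $n$, then also
$$
\max_{M\le N}|S(M;x,y)|\ge c_2^{-1}\,2^{-R/2}\sqrt N .
$$}

Proof.\,\, All functions are evaluated at $z=(x,y)$. The frequencies of each $D_{l,i}(J)$ with $J\subseteq T_k$ lie in $\Pi_{k+1}$. So Lemma 1(d) and
the definition of $E$ give $G_{k,r}\ll 2^{-r/2}$ for $R\le r\le k$.

Let $k\ge R$, $0\le i\le k-R$, $i\le j\le k$ and $J\in{\cal I}_{k,j}$. By (\ref{id}) and (\ref{G}),
\begin{equation}
\Big|M_i(J)-\sum_{n\in J}|a_n|^2\Big|\le 2^k\sum_{k-i<r\le k}G_{k,r}^{1/2}\ll 2^k\,2^{-(k-i)/4}. \label{M}
\end{equation}
The case $j=i$ yields
\begin{equation}
|S_I|\ll 2^{k/2}\,2^{-(k-i)/8}\qquad\text{for }\, I\in{\cal I}_{k,i},\,\,\, i\le k-R . \label{short}
\end{equation}
The case $i=k-R$, $J=T_k$ yields, since $R$ is large,
\begin{equation}
\Big|M_{k-R}(T_k)-\sum_{n\in T_k}|a_n|^2\Big|\le 2^{k-1}. \label{mass}
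\end{equation}

Any initial segment $T$ of $T_k$ is a disjoint union of at most $2^R$ intervals of rank $k-R$ and at most one interval of each smaller rank. We treat
the former by the Cauchy--Schwarz inequality and (\ref{mass}), and the latter by (\ref{short}). This gives
$$
|S_T|\le 2^{R/2}M_{k-R}(T_k)^{1/2}+O(2^{k/2})\ll 2^{R/2}\,2^{k/2}.
$$
For $k<R$ the final bound is trivial, as $|S_T|\le 2^k$. Summing over all $k\ge 0$ with $2^k\le N$ we obtain the first inequality.

Now let $|a_n|=1$ for all $n$. If $N<2^{R+1}$, the second inequality follows from $|S(1;x,y)|=1$. Otherwise choose $k\ge R$ with
$2^{k+1}\le N<2^{k+2}$. By (\ref{mass}) we have $M_{k-R}(T_k)\ge 2^{k-1}$, so $|S_I|^2\ge 2^{k-1-R}$ for some $I\in{\cal I}_{k,k-R}$. This $S_I$ is a
difference of two sums $S(M;x,y)$ with $M\le N$, and the second inequality follows.

\bigskip
{\bf 5.\,\, Proof of Theorem 1.}

We first show that $E$ has Hausdorff dimension at least $2-\eta$. If not, then $E$ can be covered by countably many sets $V_\nu$ whose diameters
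$\rho_\nu>0$ satisfy
$$
\sum_\nu\rho_\nu^{2-\eta}\le\frac{\varepsilon}{36}.
$$
In particular $\rho_\nu\le 1/2$. Define the integer $t_\nu\ge 1$ by $2^{-t_\nu-1}<\rho_\nu\le 2^{-t_\nu}$. Let ${\cal U}_t$ consist of all cells of
order $t$ which meet some $V_\nu$ with $t_\nu=t$. The cells meeting one such $V_\nu$ lie in a square of side $3\cdot 2^{-t}$, whose area is
$$
9\cdot 4^{-t}\le 36\rho_\nu^2\le 36\cdot 2^{-\eta t}\rho_\nu^{2-\eta}.
$$
Since $2^{-\eta}=1-2\varepsilon$, condition (\ref{U}) is satisfied.

Construct the sets $B_t$ from these families. By Lemma 5 there is a point $z\in\bigcap_t B_t$. By (\ref{BE}) it lies in $E$, and hence in some
$V_\nu$. Then every cell of order $t_\nu$ containing $z$ belongs to ${\cal U}_{t_\nu}$, so $z\notin B_{t_\nu}$. This contradiction proves the claim.

Given $C$, let $R$ be the largest integer with $c_2\,2^{R/2}\le C$. If $C_0(d)$ is large enough and $C\ge C_0(d)$, then $R$ is as large as was
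required above. By Lemma 6 the inequalities of Theorem 1 hold on $E$. By (\ref{eps}) we have $\eta\le 3\cdot 2^{-R/5}\ll C^{-2/5}$, so
$\eta\le C^{-1/3}$ after a further increase of $C_0(d)$. This completes the proof of Theorem 1.

\medskip
To deduce the Corollary, apply Theorem 1 with exponent $j$ and the weights
$$
a_n=e\Big(\sum_{2\le i\le d,\,\, i\ne j}\alpha_in^i\Big),
$$
and let $C\to\infty$. This proves the second assertion. The first one is the same statement if $d=2$. For $d\ge 3$ it follows by taking $m=d-2$ in
the standard slicing theorem.

{\bf Theorem (see \cite[Theorem 7.7]{Ma}).}\,\,{\it Let $W\subseteq\mathbb{R}^2\times\mathbb{R}^m$ and $\gamma>0$. If for every $\beta\in[0,1]^m$ the
set $W\cap(\mathbb{R}^2\times\{\beta\})$ has Hausdorff dimension at least $\gamma$, then $W$ has Hausdorff dimension at least $\gamma+m$.}

\medskip
We end with the example announced in the Introduction. For $k\ge 1$ let $q$ be the largest power of $2$ not exceeding $k$, and put $H=2^{k-1}/q$ and
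$\xi_k=1+\frac12+\dots+\frac1k$. The Rudin--Shapiro polynomials $P,Q$ of length $H$ have coefficients $\pm1$ and satisfy $|P|^2+|Q|^2=2H$ on the unit
circle \cite{Ru}. Define $a_n$ on $T_k$ so that $a_ne(n\xi_k)$ runs through the coefficients of $P$ and then those of $Q$, each repeated $q$ times.
With $\zeta=e(x-\xi_k)$, the sums of $a_ne(xn)$ over the two halves of $T_k$ have moduli
$$
|P(\zeta^q)|\,|1+\zeta+\dots+\zeta^{q-1}|\quad\text{and}\quad |Q(\zeta^q)|\,|1+\zeta+\dots+\zeta^{q-1}| .
$$
If $x-\xi_k$ is within $1/(2k)$ of an integer, one of them is at least $\frac{2}{\pi}\,q\sqrt H\gg\sqrt{k\,2^k}$. The intervals
$[\xi_k-\frac1{2k},\,\xi_k+\frac1{2k}]$ cover $[1,\infty)$, so for every $x$ this happens for infinitely many $k$. Thus $|a_n|=1$ for all $n$, and
$$
\limsup_{N\to\infty}\frac{1}{\sqrt{N\log N}}\,\Big|\sum_{n=1}^Na_n\,e(xn)\Big|>0\qquad\text{for every real }x .
$$

\end{document}
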